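\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{Homotopy groups of stable diffeomorphism groups of 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all rational homotopy groups of the diffeomorphism group of a simply-connected 4-manifold after stabilization by $S^2\times S^2$. This extends to every degree the computation of the stable mapping class group by Wall, Kreck and Quinn. We also show that only a finitely generated quotient of each integral homotopy group survives stabilization, and we compute the stable rational homology of the classifying space of the Torelli group. The proofs rest on a homomorphism defined by loops of embedded arcs. It takes the place of homological stability and of embedding calculus for middle-dimensional handles, neither of which is available in dimension 4.
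\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and setup}

Throughout, $X$ is a simply-connected closed oriented smooth 4-manifold. Let $X_0$ be the complement of an open ball in $X$, and let $X_{N+1}$ be the boundary connected sum of $X_N$ with a punctured $S^2\times S^2$. Write $D_N=\Diff_\partial(X_N)$ for the group of diffeomorphisms that are the identity near the boundary. Extension by the identity gives stabilization maps $D_N\to D_{N+1}$.

Konno and Lin \cite{KL} proved that for every $k>0$ the sequence $H_k(BD_N;\Z)$ fails to stabilize, although its analogues in all other even dimensions do. The individual groups $D_N$ can be very large. Their groups of components and the homology of their classifying spaces can be infinitely generated \cite{Bar,Kon}, and so can their higher homotopy groups \cite{AR}; see the survey \cite{KonS}. The classes constructed in \cite{KL}, however, die after one more stabilization. This raises the question of what is left of a family of 4-manifolds when arbitrarily many stabilizations are allowed. In other words, one would like to know the homotopy type of
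\[
BD_\infty=\hocolim_N BD_N,
\]
and in particular the groups $\pi_k(D_\infty)=\colim_N\pi_k(D_N)$.

Two things are known. Put $H_N=H_2(X_N;\Z)$, with its intersection form, and $O(H_\infty)=\bigcup_N O(H_N)$. By work of Wall \cite{WallD}, Kreck \cite{Kreck} and Quinn \cite{Quinn}, we have $\pi_0(D_\infty)\cong O(H_\infty)$. Galatius and Randal-Williams \cite{GRW} showed that $BD_\infty$ has the homology of an explicit infinite loop space. (For block diffeomorphisms, see also \cite{Block}.) The second result describes only the plus construction of $BD_\infty$, and does not determine its higher homotopy groups.

In dimensions $2n\geq6$, Kupers \cite{Kup} and Kupers--Randal-Williams \cite{KRWa,KRWb} pass from stable homology to homotopy groups and Torelli groups. They use homological stability and the convergence of embedding calculus for $n$-handles. In dimension 4 the first is false, and the second would concern codimension two. To our knowledge no group $\pi_k(D_\infty)$ with $k\geq1$ was known, even rationally. The purpose of this paper is to compute all of them rationally, and to prove a finiteness theorem integrally.

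\subsection{Stable homotopy groups}

Our first result says that infinite generation is an unstable phenomenon.

\begin{thm}[\textbf{Stable finiteness}]\label{thm:finite}
Let $k\geq1$.
\begin{enumerate}
\item[(a)] For every $N$, the image of $\pi_k(D_N)\to\pi_k(D_\infty)$ is a finitely generated abelian group.
\item[(b)] $\pi_k(D_\infty)$ is a finitely generated module over $\pi_0(D_\infty)$.
\end{enumerate}
\end{thm}

Put $V_N=H_N\otimes\Q$ and $V=\bigcup_NV_N$, and use the intersection form to regard tensors as multilinear forms. An element $c\in\Sym^3V$ defines a commutative product on $V$ by $\langle x*y,z\rangle=c(x,y,z)$. Its failure to be associative is the 4-tensor
\begin{equation}\label{eq:assoc}
\langle x*y,z*w\rangle-\langle x*z,y*w\rangle .
\end{equation}
This is quadratic in $c$, so it defines a linear map $\mu:\Sym^2(\Sym^3V)\to V^{\otimes4}$. The source of $\mu$ is the degree 2 part of the free graded Lie algebra on $\Sym^3V$ placed in degree 1. Let
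\[
\fg=\bigoplus_{k\geq1}\fg_k=\mathrm{Lie}(\Sym^3V)/(\ker\mu).
\]

\begin{thm}[\textbf{Stable rational homotopy groups}]\label{thm:homotopy}
As modules over $O(H_\infty)$:
\begin{enumerate}
\item[(a)] $\pi_1(D_\infty)\otimes\Q\cong\Sym^3V\oplus V$.
\item[(b)] If $k>1$ and $k\not\equiv2\pmod4$, then $\pi_k(D_\infty)\otimes\Q\cong\fg_k$.
\item[(c)] If $k\equiv2\pmod4$, then $\pi_k(D_\infty)\otimes\Q$ has a two-step filtration, one of whose quotients is $\fg_k$ while the other is the trivial module $\Q$.
\end{enumerate}
\end{thm}

\begin{ex}
An element of $\pi_1(D_N)$ defines a bundle of closed 4-manifolds over $S^2$. The isomorphism in (a) records the cubic form and the first Pontryagin class of its total space. By Theorem~\ref{thm:finite}, for fixed $N$ these two invariants determine the stable class of the element up to finitely many possibilities.
\end{ex}

\subsection{Stable homology of Torelli groups}

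Let $T_N$ be the classifying space of the Torelli group, that is, of the subgroup of $D_N$ acting trivially on $H_N$. Let $T_\infty=\hocolim_NT_N$. Cap off the universal bundle over $T_N$ by a trivial ball bundle, to get $\pi:E\to T_N$. The Poincar\'e dual of $x\in V_N$ extends uniquely to a class $x\in H^2(E;\Q)$ vanishing on the cap. Let $p_1$ and $e$ be the Pontryagin and Euler classes of the vertical tangent bundle. Fiber integration gives classes
\[
c(x,y,z)=\pi_!(xyz),\qquad p(x)=\pi_!(p_1x)\qquad\text{in }H^2(T_N;\Q).
\]

\begin{thm}[\textbf{Stable Torelli homology: concise version}]\label{thm:detect}
A class in $H_*(T_N;\Q)$ vanishes after finitely many stabilizations if and only if it pairs to zero with every polynomial in the classes $c(x,y,z)$ and $p(x)$. In particular, every class of odd degree vanishes after finitely many stabilizations.
\end{thm}

We also determine the relations. Take the polynomial ring over $\Q$ on $\Sym^3V_N\oplus V_N$, with generators written $c(x,y,z)$ and $p(x)$ and placed in degree 2. For dual bases $(v_i)$, $(v^i)$ of $V_N$ put
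\[
x*y=\sum_ic(x,y,v_i)v^i,\qquad \mathbf p=\sum_ip(v_i)v^i,\qquad \mathbf e=\sum_iv_i*v^i .
\]
Let $A_N$ be the quotient of the polynomial ring by the elements \eqref{eq:assoc}. Then $*$ is a commutative associative product on $A_N\otimes V_N$, and for $r\geq2$ the expression
\[
\kappa(x_1\cdots x_r)=\langle x_1*\cdots*x_{r-1},x_r\rangle\in A_N
\]
is symmetric in $x_1,\dots,x_r\in A_N\otimes V_N$. With $L_j$ the $j$th Hirzebruch polynomial, define
\[
\ell_j=\kappa\bigl(L_j(\mathbf p,\mathbf e^2,0,\dots,0)\bigr)\quad(j\geq2),\qquad R_N=A_N/(\ell_2,\ell_3,\dots).
\]
For example, $45\,\ell_2=7\langle\mathbf e,\mathbf e\rangle-\langle\mathbf p,\mathbf p\rangle$. The orthogonal projection $V_{N+1}\to V_N$ induces surjections $A_{N+1}\to A_N$ and $R_{N+1}\to R_N$. We write $(-)^\vee$ for the graded dual.

\begin{thm}[\textbf{Stable Torelli homology: precise version}]\label{thm:torelli}
The classes $c$ and $p$ define ring homomorphisms $R_N\to H^*(T_N;\Q)$. These induce an isomorphism of coalgebras with $O(H_\infty)$-action
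\[
\Phi:H_*(T_\infty;\Q)\longrightarrow\colim_NR_N^\vee .
\]
\end{thm}

Wall \cite{WallS} showed that the cohomology ring is the only stable invariant of $X$. Theorem~\ref{thm:torelli} is a counterpart for families. Up to rational homology, the only stable invariants of a homologically trivial family are the cohomology ring of the total space and $p_1$. The only constraint on them is the family signature theorem.

The classes $c$ and $p$ are defined for topological bundles, because rational Pontryagin classes are. Hence Theorem~\ref{thm:detect} has the following consequence.

\begin{cor}[\textbf{Smooth vs.\ topological Torelli groups}]
If a class in $H_*(T_N;\Q)$ maps to zero in the classifying space of the topological Torelli group, then it vanishes after finitely many stabilizations.
\end{cor}

\begin{rmk}
The ring $R_N$ is the 4-dimensional analogue of the ring found by Kupers and Randal-Williams \cite{KRWa} for $\#_g(S^n\times S^n)$ with $2n\geq6$. Their result holds at each finite stage in a range of degrees. This is impossible in dimension 4, where $H_1(T_N;\Q)$ can be infinite-dimensional \cite{Rub}. We obtain no bound on the number of stabilizations in Theorem~\ref{thm:detect}.
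\end{rmk}

\subsection{Tool: loops of arcs}

The group $\pi_k(D_\infty)$ is a module over an infinite orthogonal group, and a priori it could have large parts that are invisible to group homology. The main new step is to exclude this.

The manifold $X_N\natural(S^2\times D^2)$ is the complement of an arc in a copy of $X_N$. Moving the arc around a loop gives a diffeomorphism $\varphi$ of the complement. For $\beta\in\pi_k(D_N)$, the difference $\varphi\beta\varphi^{-1}-\beta$ comes from a homotopy group of the space of arcs. Arcs have codimension three, so this group is finitely generated. We obtain a homomorphism $\tau_N$ from $\pi_k(D_N)$ to a finitely generated group.

Now $S^2\times D^2$ embeds in $S^2\times S^2$ as a neighborhood of either factor. Under these two embeddings the diffeomorphisms $\varphi$ give enough transvections to generate the orthogonal group of all the hyperbolic summands. So an element of $\ker\tau_N$ becomes invariant under that group after stabilization, and invariant elements are controlled by stable homology.

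The diffeomorphisms $\varphi$ go back to Wall \cite{WallD}. Their relation to spaces of arcs is central to work of Budney--Gabai \cite{BG} and Kosanovi\'c--Teichner \cite{KT}. The use of a trivial 2-handle is related to the invariance theorem of Krannich--Kupers \cite{KK} in dimensions at least 5. Once the action of the orthogonal group is under control, we follow the method of \cite{KRWa}, adapted to the colimit.

\subsection{Outline}

Section~\ref{sec:arcs} constructs $\tau_N$ and proves the key Proposition~\ref{pro:key}. Section~\ref{sec:finite} deduces finiteness and algebraicity. Section~\ref{sec:calc} computes the invariant part of the cohomology of $T_\infty$. The main results are proved in Section~\ref{sec:proofs}. Two purely algebraic statements about $R_N$ are postponed to Section~\ref{sec:ring}.

\section{Loops of arcs and transvections}\label{sec:arcs}

\subsection{The stable mapping class group}

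We have $H_N=H_0\oplus U^N$, where $U$ is the hyperbolic plane. Let $a_i,b_i$ be the standard basis of the $i$th copy of $U$. Put $\Gamma_n=O(U^n)$ and $\Gamma=\bigcup_n\Gamma_n\subset O(H_\infty)$. Let $\Gamma^{>n}\subset\Gamma$ be the pointwise stabilizer of $U^n$.

\begin{thm}[Wall, Kreck, Quinn]\label{thm:WKQ}
Every element of $\Gamma_n$ is induced by a diffeomorphism of punctured $\#_n(S^2\times S^2)$ relative to the boundary. The map $\pi_0(D_\infty)\to O(H_\infty)$ is an isomorphism.
\end{thm}

See \cite{WallD,Kreck,Quinn}, with the correction \cite{GGHKP}. The version relative to the boundary is \cite[Theorem 3.7]{Saeki}; see also \cite[Theorem B]{OP}.

It follows that $T_\infty$ is the universal cover of $BD_\infty$. For $k\geq1$ put $\Pi_k=\pi_k(D_\infty)$, an $O(H_\infty)$-module under conjugation, and let $\Pi_k^N$ be the image of $\pi_k(D_N)$. This subgroup is preserved by $\Gamma_N$. Elements of $\Gamma^{>N}$ are realized by diffeomorphisms supported outside $X_N$. Hence they act trivially on $\Pi_k^N$ and on the image of $H_*(T_N)$ in $H_*(T_\infty)$.

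For an isotropic vector $u$ and a vector $x\perp u$ of even square, the Eichler transvection is
\[
t_{u,x}(y)=y+\langle x,y\rangle u-\langle u,y\rangle x-\tfrac12\langle x,x\rangle\langle u,y\rangle u .
\]
The \emph{root elements} are the $t_{u,v}$ with $u\in\{a_i,b_i\}$, $v\in\{a_j,b_j\}$ and $i\neq j$. Let $E_n\subset\Gamma_n$ be the subgroup they generate. We use the following classical facts, valid for $n\geq3$ \cite{WallO,Stein}. The group $\mathrm{Spin}_{n,n}(\Z)$ is generated by its root elements, and $E_n$ is its image. The subgroup $E_n$ is normal of index four, and $\Gamma_n=E_n\cdot O(U)$ for any one summand $U$.

\begin{lem}\label{lem:generate}
The group $\Gamma$ is generated by $\Gamma^{>N}$ and the transvections $t_{u,x}$ with $u\in\{a_{N+1},b_{N+1}\}$ and $x\in U^N$.
\end{lem}

\begin{proof}
Since $\Gamma^{>N}$ contains a copy of $O(U)$, it suffices to obtain the root elements. Those with both indices greater than $N$ lie in $\Gamma^{>N}$. Those with exactly one such index are conjugate under $\Gamma^{>N}$ to listed elements. If $u,v\in U^N$, the commutator of $t_{a_{N+1},u}$ and $t_{b_{N+1},v}$ is $t_{u,v}^{\pm1}$.
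\end{proof}

An \emph{FI-module} is a sequence $M_0\to M_1\to\cdots$ of abelian groups with compatible actions of the symmetric groups $S_N$, such that permutations of $\{N+1,\dots,N'\}$ act trivially on the image of $M_N$ in $M_{N'}$. Finitely generated FI-modules are closed under tensor products \cite{CEF} and under submodules \cite{CEFN}.

The unordered configuration space of $N$ points in $D^4$ has fundamental group $S_N$. Translating the $S^2\times S^2$ summands around loops therefore gives compatible homomorphisms $S_N\to\pi_0(D_N)$. These make the groups $\pi_k(D_N)$, and the other sequences of groups below, into FI-modules.

\subsection{Spaces of arcs}

Let $Y_N=X_N\natural D^4$, where the extra ball is attached away from the stabilizations, so that $Y_N\subset Y_{N+1}$. Let $\alpha:I\times D^3\to Y_N$ be a tubular neighborhood of an unknotted proper arc in the extra ball. Its exterior is
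\[
Z_N\cong X_N\natural(S^2\times D^2).
\]
Let $\cA_N$ be the component of $\alpha$ in the space of embeddings $I\times D^3\to Y_N$ that agree with $\alpha$ near $\partial I\times D^3$. The group $\Diff_\partial(Z_N)$ acts on the pointed space $(\cA_N,\alpha)$.

An action on a module is \emph{nilpotent} if there is a finite invariant filtration with trivial action on the quotients.

\begin{lem}\label{lem:arcs}
\begin{enumerate}
\item[(i)] Sending a loop of arcs to the sphere it sweeps out identifies $\pi_1(\cA_N)$ with the subgroup of vectors of even square in $H_N$.
\item[(ii)] For $q\geq2$, the FI-module $N\mapsto\pi_q(\cA_N)$ is finitely generated.
\item[(iii)] If a subgroup $G\subset\pi_0\Diff_\partial(Z_N)$ acts nilpotently on $H_2(Y_N;\Q)$, then it acts nilpotently on $\pi_q(\cA_N)\otimes\Q$ for $q\geq2$.
\end{enumerate}
\end{lem}

\begin{proof}
By Dax's theorem \cite{Dax,KT}, the fundamental group of the space of unframed arcs in the simply-connected manifold $Y_N$ is $\pi_2(Y_N)=H_N$. The space of framings of an arc is $\Omega SO(3)$, which has $\pi_1=0$ and $\pi_0=\Z/2$. The connecting map to $\Z/2$ is evaluation of $w_2$. This proves (i).

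Choose disjoint subintervals $J_0,\dots,J_r$ in the interior of $I$. For nonempty $S\subset\{0,\dots,r\}$, consider the space of embeddings of $(I\setminus\bigcup_{i\in S}J_i)\times D^3$ in $Y_N$ with the same boundary condition. It is naturally equivalent to the space of $|S|-1$ distinct framed points in $Y_N$. The theorem of Goodwillie, Klein and Weiss \cite{GK,GW} applies, since arcs have codimension three. It says that the map from the space of embeddings of $I\times D^3$ to the homotopy limit of these spaces has connectivity tending to infinity with $r$, independently of the target. Fix $r$ so that this map is an isomorphism on $\pi_q$.

The homotopy limit is a finite iterated homotopy pullback. Use the exact sequences of these pullbacks, and of the fibrations that forget a frame or a point. They give a finite filtration of $\pi_q(\cA_N)$ whose quotients are subquotients of the groups
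\[
\pi_m(SO(4))\quad\text{and}\quad\pi_m(Y_N\setminus F),\qquad q\leq m\leq q+r,
\]
where $F$ is a set of fewer than $r$ points on the arc. The filtration is natural for $\Diff_\partial(Z_N)$ and for stabilization, and the action on $\pi_m(SO(4))$ is trivial.

The space $Y_N\setminus F$ is homotopy equivalent to a wedge of 2-spheres indexed by a basis of $H_N$ and of $|F|$ three-spheres. By Hilton's theorem \cite{Hilton}, $\pi_m(Y_N\setminus F)$ is finitely generated, and is generated by the images of subwedges with fewer than $m$ spheres. So these groups form a finitely generated FI-module, and (ii) follows. The rational homotopy Lie algebra of $Y_N\setminus F$ is free. Its lower central quotients are Lie powers of the reduced homology, on which $G$ acts nilpotently. This proves (iii).
\end{proof}

\subsection{The homomorphism $\tau_N$}

Isotopy extension gives a fibration sequence
\[
\Diff_\partial(Z_N)\to\Diff_\partial(Y_N)\to\cA_N .
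\]
Let $s:D_N\to\Diff_\partial(Z_N)$ be extension by the identity. Its composite to $\Diff_\partial(Y_N)$ is a weak equivalence. Hence the connecting maps of the fibration are injective.

By Lemma~\ref{lem:arcs}(i) we have $U^N\subset\pi_1(\cA_N)$. Let $\varphi_x\in\pi_0\Diff_\partial(Z_N)$ be the image of $x\in U^N$. Fix $k\geq1$ and put
\[
P_N=\pi_{k+1}(\cA_N)=\ker\bigl(\pi_k\Diff_\partial(Z_N)\to\pi_k\Diff_\partial(Y_N)\bigr).
\]
Under this identification, the action of $\pi_0\Diff_\partial(Z_N)$ on arcs corresponds to conjugation. Since $\varphi_x$ is isotopic to the identity in $Y_N$, the following definition makes sense.

\begin{defi}
For $\beta\in\pi_k(D_N)$ and $x\in U^N$, put
\[
\tau_N(\beta)(x)=\varphi_x\cdot s(\beta)-s(\beta)\in P_N .
\]
This defines a homomorphism $\tau_N$ from $\pi_k(D_N)$ to the group $Z^1(U^N;P_N)$ of crossed homomorphisms.
\end{defi}

If $g\in\pi_0(D_N)$ preserves $U^N$, then $g\varphi_xg^{-1}=\varphi_{gx}$. So $\tau_N$ is equivariant for such $g$.

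\begin{pro}\label{pro:key}
If $\tau_N(\beta)=0$, then the image of $\beta$ in $\Pi_k$ is fixed by $\Gamma$.
\end{pro}

\begin{proof}
We first compute the action of $\varphi_x$ on $H_2(Z_N)=H_N\oplus\Z m$, where $m$ is the meridian sphere of the arc. It fixes $m$, which lies in the boundary. Let $f_t$ be an isotopy of $Y_N$ from the identity to $\varphi_x$ that moves the arc around the loop $x$. Let $F\subset X_N$ be a closed surface representing $y\in H_N$. The track of $F$ is a 3-chain in $Y_N$ with boundary $\varphi_x(F)-F$. So $\varphi_x(y)-y$ is $m$ times the intersection number of this chain with the core arc. Up to sign, that is the intersection number of $F$ with the sphere swept out by the loop $f_t^{-1}\alpha$, which represents $-x$. Thus
\[
\varphi_x(y)=y\pm\langle x,y\rangle m ,
\]
with a sign depending only on orientation conventions.

Let $u$ be $a_{N+1}$ or $b_{N+1}$. It is represented by a sphere with trivial normal bundle in the last summand of $X_{N+1}$. So there is an embedding $J_u:Z_N\to X_{N+1}$ that sends $m$ to $u$ and whose restriction to $X_N$ is isotopic to the inclusion. Transport $\varphi_x$ by $J_u$ and extend it by the identity. The induced isometry of $H_N\oplus U$ agrees with $t_{u,\pm x}$ on $H_N\oplus\Z u$. It therefore equals $t_{u,\pm x}$, because an isometry of $U$ fixing $u$ is the identity.

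Now apply $J_u$ to the equation $\varphi_x\cdot s(\beta)=s(\beta)$. By Theorem~\ref{thm:WKQ}, the image of $\beta$ in $\Pi_k$ is fixed by $t_{u,x}$ for both choices of $u$ and all $x\in U^N$. It is also fixed by $\Gamma^{>N}$. Lemma~\ref{lem:generate} finishes the proof.
\end{proof}

\begin{cor}\label{cor:key}
Let $\Pi_k^\Gamma\subset\Pi_k$ be the subgroup of $\Gamma$-invariants.
\begin{enumerate}
\item[(i)] The images of the groups $\Pi_k^N$ in $\Pi_k/\Pi_k^\Gamma$ form a finitely generated FI-module.
\item[(ii)] Every unipotent element $g\in\Gamma_N$ acts unipotently on $\Pi_k^N\otimes\Q$.
\end{enumerate}
\end{cor}

\begin{proof}
Evaluating $\tau_N(\beta)$ on the vectors $a_i,b_i$ gives a map
\[
\pi_k(D_N)\to P_N\otimes\Z^{2N}
\]
with the same kernel as $\tau_N$. It is $S_N$-equivariant. It also commutes with stabilization. Indeed, $\varphi_{a_{N+1}}$ and $\varphi_{b_{N+1}}$ can be supported in the union of the extra ball, the last summand and a collar of the boundary, which misses the support of $\beta$. So this is a map of FI-modules, and its target is finitely generated by Lemma~\ref{lem:arcs}(ii). Hence $N\mapsto\pi_k(D_N)/\ker\tau_N$ is finitely generated. By Proposition~\ref{pro:key} it surjects onto the FI-module in (i).

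For (ii), lift $g$ to $\pi_0(D_N)$. The group generated by $g$ and the $\varphi_x$ acts nilpotently on $H_2(Y_N;\Q)$. By Lemma~\ref{lem:arcs}(iii), $P_N\otimes\Q$ has a finite filtration on whose quotients $Q_i$ this group acts trivially. The induced filtration of $Z^1(U^N;P_N\otimes\Q)$ has quotients contained in $\mathrm{Hom}(U^N,Q_i)$, where $g$ acts unipotently. So some power $(g-1)^d$ maps $\pi_k(D_N)\otimes\Q$ into $\ker\tau_N\otimes\Q$. By Proposition~\ref{pro:key}, $(g-1)^{d+1}$ vanishes on $\Pi_k^N\otimes\Q$.
\end{proof}

\section{Finiteness and algebraicity}\label{sec:finite}

\subsection{Stable homology}

Let $\cM$ be the covering space of $BD_\infty$ corresponding to $\Gamma\subset O(H_\infty)$. There is a fibration sequence
\begin{equation}\label{eq:fib}
T_\infty\to\cM\to B\Gamma .
\end{equation}
The monodromy over $\cM$ fixes $V_0$, so elements of $V_0$ define degree 2 classes on the capped-off universal bundles. Fix a basis of $V_0$. For a monomial $m$ of degree greater than 4 in this basis, $p_1$ and $e$, fiber integration gives a class $\kappa_m\in H^{|m|-4}(\cM;\Q)$. Let $K$ be the polynomial ring on symbols $\kappa_m$ indexed by these monomials.

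\begin{thm}[Galatius--Randal-Williams]\label{thm:GRW}
The groups $H_q(\cM;\Z)$ are finitely generated, and $K\to H^*(\cM;\Q)$ is an isomorphism.
\end{thm}

\begin{proof}
We use the following result of \cite{GRW}, which holds in dimension 4. Let $\theta:B\to BSO(4)$ be a map with $B$ simply-connected and such that $S^4$ admits a $\theta$-structure. Give $X_0$ a $\theta$-structure whose underlying map $X_0\to B$ is 2-connected, and extend it to $X_N$ by framings of the added summands. Then the homotopy colimit of the corresponding components of the moduli spaces of $\theta$-manifolds has the integral homology of a component of $\Omega^\infty MT\theta$.

Take for $B$ the homotopy pullback of
\[
BSO(4)\xrightarrow{\ w_2\ }K(\Z/2,2)\xleftarrow{\ w_2(X)\ }K(H_0,2).
\]
Since $H^i(X_N,\partial X_N)$ vanishes for $i\leq1$ with any coefficients, the space of $\theta$-structures on $X_N$ relative to the boundary is homotopy discrete. Its components are the homomorphisms $H_N\to H_0$ compatible with $w_2$. We take the one given by orthogonal projection. Its stabilizer in $D_N$ consists of the diffeomorphisms fixing $H_0$ pointwise. So the homotopy colimit in question is $\cM$.

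The space $B$ has finite type, and $H^*(B;\Q)=\Sym(V_0)\otimes\Q[p_1,e]$. Both assertions follow from the Thom isomorphism for $MT\theta$.
\end{proof}

\subsection{Small modules}

\begin{defi}
A $\Gamma$-module $M$ is \emph{basic} if it is the union of subgroups $M_0\subset M_1\subset\cdots$ such that $M_n$ is preserved by $\Gamma_n$ and fixed pointwise by $\Gamma^{>n}$, and the FI-module $n\mapsto M_n$ is finitely generated. It is \emph{small} if it has a finite filtration with basic quotients.
\end{defi}

Arguments of the following kind appear in work of Kupers and Miller \cite{KM}.

\begin{lem}\label{lem:small}
\begin{enumerate}
\item[(i)] Small modules are closed under subquotients, extensions, $\otimes$ and $\mathrm{Tor}$.
\item[(ii)] If $M$ is small, then each $H_p(\Gamma;M)$ is finitely generated.
\item[(iii)] Let $Y$ be a connected space with $\pi_1(Y)=\Gamma$ whose higher homotopy groups are small. Then each $H_q(Y;\Z)$ is finitely generated.
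\end{enumerate}
\end{lem}

\begin{proof}
(i) Finitely generated FI-modules are closed under subquotients and tensor products. They have resolutions by finitely generated free FI-modules, whose values are free abelian groups, so they are closed under $\mathrm{Tor}$ as well. Passing to colimits gives the same closure properties for basic modules. The exact sequences for $\otimes$ and $\mathrm{Tor}$ give them for small modules.

(ii) We may assume that $M$ is basic. Then $U^n\mapsto M_n$ is a functor on isometric embeddings, that is, a coefficient system for the groups $\Gamma_n$. Such a system has \emph{finite degree} if it vanishes for large $n$, or, inductively, if $M_n\to M_{n+1}$ is injective for large $n$ and the system of cokernels has finite degree. For a finitely generated FI-module these kernels vanish for large $n$, by the noetherian property. The cokernels form a finitely generated FI-module with generators in lower degree. Hence our system has finite degree.

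For systems of finite degree, $H_p(\Gamma_n;M_n)$ is independent of $n$ for large $n$ \cite[Section 5.4]{RWW}. This group is finitely generated, since $M_n$ is finitely generated and arithmetic groups are of type $FP_\infty$ \cite{BS}.

(iii) Let $M$ be basic and $m\geq2$. Take a free resolution as in (i) and apply the Dold--Kan correspondence. This presents $K(M_n,m)$ as the classifying space of a simplicial abelian group $Q_{\bullet,n}$, where each $n\mapsto Q_{s,n}$ is a finitely generated free FI-module. The spectral sequence
\[
E^1_{s,t}=\Lambda^tQ_{s,n}\Longrightarrow H_{s+t}(K(M_n,m);\Z)
\]
shows that the homology groups of $K(M,m)$ are basic.

Refine the Postnikov tower of $Y$ so that each fiber has this form. The Serre spectral sequences of the universal covers and (i) show that the homology groups of $\widetilde Y$ are small. Now apply (ii) to the spectral sequence of $\widetilde Y\to Y\to B\Gamma$.
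\end{proof}

\begin{pro}\label{pro:finite}
For $k\geq1$, the abelian groups $\Pi_k^\Gamma$ and $\Pi_k^N$ are finitely generated, and the module $\Pi_k$ is small.
\end{pro}

\begin{proof}
Assume inductively that $\Pi_j$ is small for $1\leq j<k$. We have $\pi_1(\cM)=\Gamma$ and $\pi_{j+1}(\cM)=\Pi_j$. Form $\cM'\supset\cM$ by attaching cells to kill the submodule $\Pi_k^\Gamma\subset\pi_{k+1}(\cM)$ and all higher homotopy groups. By Corollary~\ref{cor:key}(i), $\pi_{k+1}(\cM')=\Pi_k/\Pi_k^\Gamma$ is basic. So $\cM'$ has finitely generated homology groups by Lemma~\ref{lem:small}(iii).

The pair $(\cM',\cM)$ is $(k+1)$-connected, and $\pi_{k+2}(\cM',\cM)=\Pi_k^\Gamma$ has trivial $\Gamma$-action. The relative Hurewicz theorem gives an exact sequence
\[
H_{k+2}(\cM';\Z)\to\Pi_k^\Gamma\to H_{k+1}(\cM;\Z).
\]
By Theorem~\ref{thm:GRW}, $\Pi_k^\Gamma$ is finitely generated, and hence basic. The other two assertions now follow from Corollary~\ref{cor:key}(i).
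\end{proof}

\subsection{Algebraic modules}

\begin{defi}
A $\Q[\Gamma]$-module is \emph{algebraic} if
\begin{enumerate}
\item[(A1)] every vector is fixed by some $\Gamma^{>n}$, and
\item[(A2)] for every $n\geq3$, its restriction to $E_n$ is a sum of finite-dimensional algebraic representations of $SO_{n,n}$.
\end{enumerate}
\end{defi}

These conditions pass to subquotients.

\begin{pro}\label{pro:algebraic}
Each $H_q(T_\infty;\Q)$ is algebraic.
\end{pro}

\begin{proof}
We have already noted (A1). We claim that (A2) holds for any module on which each $E_n$ acts locally finitely and the root elements act locally unipotently. Consider a finite-dimensional $E_n$-submodule, and pull it back to $\mathrm{Spin}_{n,n}(\Z)$. By superrigidity \cite{BMS,Mar}, it agrees with an algebraic representation of $\mathrm{Spin}_{n,n}$ on a subgroup of finite index. A unipotent operator is determined by any one of its positive powers. So the two representations agree on root elements, and hence on all of $\mathrm{Spin}_{n,n}(\Z)$. The kernel $\{\pm1\}$ of the map to $SO_{n,n}$ acts trivially, and the claim follows.

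The hypothesis of the claim holds for $\Pi_k\otimes\Q$, by Proposition~\ref{pro:finite} and Corollary~\ref{cor:key}(ii). It is preserved by subquotients and tensor products. It is also preserved by extensions, because $E_n$ is finitely generated. By the Postnikov tower of the simply-connected space $T_\infty$, the module $H_q(T_\infty;\Q)$ is obtained from the $\Pi_k\otimes\Q$ by finitely many such operations.
\end{proof}

\begin{lem}\label{lem:borel}
On algebraic modules, the coinvariants functor $M\mapsto M_\Gamma$ is exact, and $M^\Gamma\to M_\Gamma$ is injective. The map $M\to M_\Gamma$ induces isomorphisms
\[
H_p(\Gamma;M)\cong H_p(\Gamma;\Q)\otimes M_\Gamma .
\]
\end{lem}

\begin{proof}
Put $E_\infty=\bigcup_nE_n$. Since $\Gamma=E_\infty\Gamma^{>n}$ for every $n$, condition (A1) shows that $\Gamma$ acts trivially on $M_{E_\infty}$. So $M_\Gamma=\colim_nM_{E_n}$. The first two assertions follow, because $M$ is semisimple over each $E_n$.

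By Borel's vanishing theorem \cite{Borel}, $H_p(E_n;W)=0$ for every nontrivial irreducible algebraic representation $W$ of $SO_{n,n}$, once $n$ is large compared with $p$. The range is independent of $W$ \cite{Tsh}. Taking colimits gives $H_p(E_\infty;M)\cong H_p(E_\infty;\Q)\otimes M_\Gamma$. Now take coinvariants under the finite group $\Gamma/E_\infty$.
\end{proof}

\section{Calculation}\label{sec:calc}

\subsection{Relations among the characteristic classes}

We recall two facts. The tautological flat bundle over $B\Gamma_n$ splits as a sum $H^+\oplus H^-$ of definite subbundles. Borel \cite{Borel} showed that $H^*(B\Gamma;\Q)$ is the polynomial ring on the classes $\mathrm{ch}_{2i}((H^+-H^-)\otimes\mathbb C)$, $i\geq1$. Atiyah's family signature theorem \cite{Ati} says that, for a bundle of closed oriented 4-manifolds, the class $\kappa_{L_j}=\pi_!L_j(p_1,e^2,0,\dots,0)$ is a nonzero multiple of $\mathrm{ch}_{2j-2}((H^+-H^-)\otimes\mathbb C)$, formed from the second cohomology of the fibers.

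\begin{pro}\label{pro:relations}
The classes $c$ and $p$ define ring homomorphisms $\rho_N:R_N\to H^*(T_N;\Q)$, compatible with stabilization and with the action of $\pi_0(D_N)$. For a monomial $m$ of degree greater than 4 in $V_N$, $p_1$ and $e$, we have $\rho_N(\kappa(m))=\pi_!(m)$. Here $\kappa(m)$ is formed by substituting $\mathbf p,\mathbf e$ for $p_1,e$.
\end{pro}

\begin{proof}
Let $u\in H^4(E;\Q)$ be dual to the central section of the cap. By the Leray--Hirsch theorem, $H^*(E;\Q)$ is free over $H^*(T_N;\Q)$ on $1$, the $v_i$, and $u$. The classes $x\in V_N$, $p_1$, $e$ and $u$ restrict to zero on the section, so their products with $u$ vanish. Hence $(u,v^i,1)$ is the basis dual to $(1,v_i,u)$ for the pairing $\pi_!(ab)$. Expanding in this basis gives
\[
xy=x*y+\langle x,y\rangle u,\qquad p_1=\mathbf p+3\,\mathrm{sign}(X)\,u .
\]
The Euler class is the restriction of the fiberwise diagonal class to the diagonal. So $e=2u+\sum_iv_iv^i=\mathbf e+\chi u$, where $\chi$ is the Euler characteristic of the fiber.

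Associativity of the cup product gives the relations \eqref{eq:assoc}. In a product with at least two factors, the multiples of $u$ in $p_1$ and $e$ contribute nothing. This gives the formula for $\pi_!(m)$. In particular $\ell_j$ maps to $\kappa_{L_j}$, which vanishes for $j\geq2$ because the monodromy is trivial.

In a stabilized bundle, $a_{N+1}$ and $b_{N+1}$ are supported in a product subbundle with parallelizable fiber, and are pulled back from that fiber. So $c$ and $p$ vanish when one argument lies in the new summand, and they are unchanged on $V_N$. Equivariance is clear.
\end{proof}

Put $C=\colim_NR_N^\vee$. The duals of the $\rho_N$ give an equivariant coalgebra map $\Phi:H_*(T_\infty;\Q)\to C$. In each degree $C$ is algebraic: $R_N^\vee$ is an algebraic representation of $O(V_N)$, and its image in $C$ is fixed by $\Gamma^{>N}$.

\subsection{Key calculation}

The following statement from invariant theory is proved in Section~\ref{sec:ring}.

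\begin{pro}\label{pro:invariants}
The homomorphism $K\to A_N^{\Gamma_N}$ given by $\kappa_m\mapsto\kappa(m)$ is an isomorphism in any given degree once $N$ is large.
\end{pro}

The coefficient of $p_1^j$ in $L_j$ is nonzero. So $\kappa_{L_2},\kappa_{L_3},\dots$ are part of a system of polynomial generators of $K$. Let $\overline K$ be the quotient of $K$ by these elements.

\begin{thm}\label{thm:coinv}
The map $\Phi$ induces an isomorphism on $\Gamma$-coinvariants.
\end{thm}

\begin{proof}
Put $\Lambda=H^*(B\Gamma;\Q)$ and $I=H^*(T_\infty;\Q)^\Gamma$. Thus $I$ is the dual of $H_*(T_\infty;\Q)_\Gamma$. By Proposition~\ref{pro:algebraic} and the dual of Lemma~\ref{lem:borel}, the cohomology spectral sequence of \eqref{eq:fib} has $E_2=\Lambda\otimes I$ as a $\Lambda$-module. It converges to $K$. By the results of Borel and Atiyah, $\Lambda$ maps isomorphically onto $\Q[\kappa_{L_2},\kappa_{L_3},\dots]\subset K$. In particular, $K$ is a free $\Lambda$-module.

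We show by induction on $q$ that $I^q$ consists of permanent cycles. Suppose this holds for $I^{<q}$. Then $I^{<q}$ is finite-dimensional, and we can lift a basis of it to $K$. The lifts are linearly independent in $\overline K$, because $\Lambda^{>0}$ restricts to zero on the fiber. So they are part of a $\Lambda$-basis of $K$, and $\Lambda\otimes I^{<q}\to K$ is injective. Its image lies in the part of the filtration whose graded pieces are the rows of $E_\infty$ below row $q$. Comparing dimensions gives $E_\infty=E_2$ in these rows. So no differential enters them, and $I^q$ consists of permanent cycles.

The spectral sequence therefore collapses, and restriction to the fiber gives an isomorphism $\overline K\cong I$.

The dual of $C_\Gamma$ is $\lim_NR_N^{\Gamma_N}$. The elements $\ell_j$ are invariant, and taking invariants of algebraic representations is exact. So Proposition~\ref{pro:invariants} gives $\overline K\cong\lim_NR_N^{\Gamma_N}$. By Proposition~\ref{pro:relations}, the composite
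\[
\overline K\xrightarrow{\ \cong\ }(C_\Gamma)^\vee\xrightarrow{\ \Phi^\vee\ }I
\]
is restriction to the fiber. Hence $\Phi^\vee$ is an isomorphism.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Part (a) is contained in Proposition~\ref{pro:finite}. Part (b) follows from it as well, because a small module is finitely generated over $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torelli}]
Let $M$ be the kernel or the cokernel of $\Phi$ in some degree. It is algebraic by Proposition~\ref{pro:algebraic}. Theorem~\ref{thm:coinv} and Lemma~\ref{lem:borel} give $M_\Gamma=0$, and therefore $M^\Gamma=0$.

Apply this argument with $X\#n(S^2\times S^2)$ in place of $X$. The map $\Phi$ is unchanged, and $\Gamma$ is replaced by $\Gamma^{>n}$. So $M^{\Gamma^{>n}}=0$ for all $n$. By (A1), $M=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:detect}]
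The maps $R_N^\vee\to R_{N+1}^\vee$ are injective. By Theorem~\ref{thm:torelli}, a class in $H_*(T_N;\Q)$ therefore vanishes in the colimit exactly when its image in $R_N^\vee$ is zero.
\end{proof}

For a simply-connected cocommutative graded coalgebra $C'$, let $\cL C'$ be Quillen's differential graded Lie algebra. It is free on the desuspension of the positive-degree part of $C'$, and its differential is induced by the coproduct. The last ingredient is the following computation, proved in Section~\ref{sec:ring}.

\begin{pro}\label{pro:lie}
We have $H_1(\cL C)=\Sym^3V\oplus V$. For $k>1$ there is an equivariant surjection $H_k(\cL C)\to\fg_k$. Its kernel is the trivial module $\Q$ if $k\equiv2\pmod4$, and is zero otherwise. The kernel lies in bracket length 2 and $\fg_k$ lies in bracket length $k$. Moreover, for $N$ large compared with $k$, the element $-1\in O(H_N)$ acts on $H_k(\cL R_N^\vee)$ by $(-1)^k$.
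\end{pro}

\begin{proof}[Proof of Theorem~\ref{thm:homotopy}]
For every simply-connected space $Y$, Quillen \cite{Quillen} constructs a natural convergent spectral sequence
\[
H_k\bigl(\cL H_*(Y;\Q)\bigr)\Longrightarrow\pi_{k+1}(Y)\otimes\Q .
\]
It comes from the filtration by bracket length, and its differentials lower $k$ by one. No finite type hypothesis is needed. Take $Y=T_\infty$. By Theorem~\ref{thm:torelli}, we get an $O(H_\infty)$-equivariant spectral sequence from $H_k(\cL C)=\colim_NH_k(\cL R_N^\vee)$ to $\Pi_k\otimes\Q$.

Suppose that a differential sends a class $\xi$ of degree $k$ to $\eta$. For $N$ large, both are represented by classes coming from $\cL R_N^\vee$. Then $-1\in O(H_N)\subset O(H_\infty)$ acts on $\xi$ by $(-1)^k$ and on $\eta$ by $(-1)^{k-1}$. Equivariance forces $\eta=0$. So the spectral sequence collapses, and the theorem follows from Proposition~\ref{pro:lie}.
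\end{proof}

\section{The ring of stable characteristic classes}\label{sec:ring}

It remains to prove Propositions~\ref{pro:invariants} and~\ref{pro:lie}. The \emph{weight} of a homogeneous element of $A_N$ is its degree as a polynomial in $c$ and $p$. The description of invariants by graphs is standard; compare \cite{KRWa}.

\begin{proof}[Proof of Proposition~\ref{pro:invariants}]
For $N\geq2$ the group $\Gamma_N$ is Zariski dense in $O_{N,N}$, so the two groups have the same invariants. Let $N$ be large compared with $r$. The fundamental theorems of invariant theory identify $(V_N^{\otimes r})^{O_{N,N}}$ with a direct sum over the partial matchings of the $r$ factors. Each matched pair carries the tensor dual to the form on $U^N$, and each unmatched factor carries a copy of $V_0$. We may use the tensor $\sum_iv_i\otimes v^i$ of all of $V_N$ at the matched pairs instead, since this change is unitriangular and commutes with permutations.

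Now pass to the polynomial ring on $\Sym^3V_N\oplus V_N$. In a range of weights growing with $N$, its invariants have a basis indexed by isomorphism classes of graphs. A graph has trivalent vertices representing $c$, univalent vertices representing $p$, and legs labeled by basis vectors of $V_0$. Every component contains a vertex.

The ideal generated by \eqref{eq:assoc} is the image of an equivariant map from the tensor product of $V_N^{\otimes4}$ with the polynomial ring. Apply the same description to the invariants of the source. It shows that the invariants in the ideal are spanned by the differences of graphs related by a Whitehead move. Such a move contracts an edge joining two distinct trivalent vertices and expands it again in another way.

A Whitehead move preserves the following data for each component: the first Betti number $b$, the number $s$ of univalent vertices, and the leg labels $x_1,\dots,x_n$. These data also determine a connected graph up to moves. Indeed, cutting $b$ edges leaves a tree, and trivalent trees with the same labeled leaves are related by moves.

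The class of a connected graph with these data is $\kappa(\mathbf e^b\mathbf p^sx_1\cdots x_n)$. The data occur exactly when $4b+4s+2n>4$. Since disjoint union corresponds to multiplication, the monomials in the $\kappa_m$ map to a basis of the invariants of $A_N$.
\end{proof}

\begin{lem}\label{lem:regular}
Fix $w$. For $N$ large, $\ell_2,\ell_3,\dots$ is a regular sequence in $A_N$ in weights at most $w$.
\end{lem}

\begin{proof}
Replacing $X$ by a stabilization, we may assume $\dim V_0\geq3w$. Let $M$ be the kernel of multiplication by $\ell_j$ on the part of $A_N/(\ell_2,\dots,\ell_{j-1})$ of some weight at most $w$. Only finitely many $j$ are relevant. By Proposition~\ref{pro:invariants}, $M^{\Gamma_N}=0$ for $N$ large, since the $\kappa_{L_j}$ form a regular sequence in $K$.

Every irreducible $O(V_N)$-summand of $M$ is a quotient of $V_N^{\otimes r}$ for some $r\leq3w$. Over $\mathbb C$, Witt's theorem moves a generic $r$-tuple of vectors into $V_0\otimes\mathbb C$. So the translates of $V_0^{\otimes r}$ span $V_N^{\otimes r}$, and $V_0^{\otimes r}$ has nonzero image in the summand. This image consists of $\Gamma_N$-invariants. Hence $M=0$.
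\end{proof}

Write $A_N=F_N\otimes\Sym(V_N)$, where $F_N$ is the quadratic algebra generated by the $c(x,y,z)$ subject to \eqref{eq:assoc}. We use the following theorem of Kupers and Randal-Williams \cite{KRWc}. See also the independent work of Felder, Naef and Willwacher \cite{FNW}.

\begin{thm}[Stable Koszulness]\label{thm:koszul}
Fix $w$. For $N$ large, the part of $\mathrm{Tor}_i^{F_N}(\Q,\Q)$ of weight $w$ vanishes unless $i=w$.
\end{thm}

\begin{rmk}
In \cite{KRWc} this algebra appears as the algebra of twisted Miller--Morita--Mumford classes, spanned by trivalent graphs modulo Whitehead moves. It is treated there as a representation of the Brauer category. The symplectic and orthogonal versions differ by a sign twist, and the particular form on $V_N$ is irrelevant after extending scalars. One may also divide by the quadric $\kappa(\mathbf e^2)$, as is done in \cite{KRWc}. This does not affect Koszulness, since that quadric is a non-zero-divisor in a stable range by the proof of Lemma~\ref{lem:regular}. Among our main results, only Theorem~\ref{thm:homotopy} uses Theorem~\ref{thm:koszul}.
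\end{rmk}

\begin{proof}[Proof of Proposition~\ref{pro:lie}]
An element of $\cL R_N^\vee$ or $\cL A_N^\vee$ of weight $w$ and bracket length $i\leq w$ has degree $2w-i\geq w$. So in degree $k$ only weights at most $k$ occur. We take $N$ large compared with $k$.

The enveloping algebra of $H_*(\cL F_N^\vee)$ is $\mathrm{Ext}_{F_N}(\Q,\Q)$, and bracket length corresponds to homological degree. By Theorem~\ref{thm:koszul}, $H_*(\cL F_N^\vee)$ is concentrated in $i=w$ in our range of weights. That part is the free Lie algebra on $\Sym^3V_N$ modulo the annihilator of the relations \eqref{eq:assoc}. The annihilator is $\ker\mu$. So we obtain the Lie algebra $\fg(N)$ defined like $\fg$, with $V_N$ in place of $V$. The polynomial factor of $A_N$ adds a copy of $V_N$ in degree 1. Thus, in our range,
\[
H_*(\cL A_N^\vee)=\fg(N)\oplus V_N ,
\]
and the part of degree $k$ has weight $k$.

For a simply-connected commutative graded algebra $A$ of finite type, $H_k(\cL A^\vee)$ is dual to the space of generators of degree $k+1$ in the minimal Sullivan model of $A$. Take a minimal model of $A_N$ graded by weight. For $j\geq2$, adjoin a generator $y_j$ of degree $4j-5$ and weight $2j-2$, whose differential is a polynomial in $c$ and $p$ representing $\ell_j$. The new algebra is still minimal, since these polynomials have weight at least 2. By Lemma~\ref{lem:regular}, it maps quasi-isomorphically to $R_N$ in our range of weights.

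Hence $H_k(\cL R_N^\vee)\to H_k(\cL A_N^\vee)$ is surjective. Its kernel is spanned by the dual of $y_j$ if $k=4j-6$, and is zero for all other $k$. This class has bracket length $2(2j-2)-(4j-6)=2$. It is invariant under $O(V_N)$ and compatible with stabilization, because $\ell_j$ is. Passing to the colimit gives the stated description of $H_k(\cL C)$.

Finally, $-1\in O(H_N)$ acts on weight $w$ by $(-1)^w$. The weights occurring in degree $k$ are $k$ and, when $k=4j-6$, the even number $2j-2$. So $-1$ acts by $(-1)^k$.
\end{proof}

\end{document}
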